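\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, hyperref, enumerate}
\usepackage[paper=a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\cd}{{\mathbb{C}^2}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\cdd}{\overline{\mathbb{D}}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\jstar}{J^\star}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{question}[prop]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

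\begin{document}

\title[Hyperbolicity and the topology of Julia sets]{The topology of the Julia sets determines hyperbolicity for polynomial automorphisms of $\cd$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that whether a complex Hénon map is uniformly hyperbolic depends only on the homeomorphism type of the space $J^+\cup J^-$. No conjugacy and no assumption on the Jacobian are needed. The main step is that every local topological product structure on $J^-$ is holomorphic, provided the map is stably disconnected. In particular, a dissipative map is hyperbolic if and only if $J^-$ is locally homeomorphic to the product of a disk with some space at every point of $\jstar$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} This paper answers the following question.

\begin{question}\label{q:main}
Can one tell whether a complex Hénon map is hyperbolic from the topology of its Julia sets alone?
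\end{question}

A \emph{complex Hénon map} is a polynomial automorphism $f$ of $\cd$ of dynamical degree $d\geq 2$. We put it in the normal form of \cite{fm}. It is \emph{dissipative} if $\abs{\jac f}<1$ and \emph{conservative} if $\abs{\jac f}=1$. Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbits, and put
$$U^\pm=\cd\setminus K^\pm,\qquad J^\pm=\partial K^\pm,\qquad J=J^+\cap J^-,\qquad \cJ=J^+\cup J^-.$$
The closure of the set of saddle periodic points is denoted by $\jstar$. The map is \emph{hyperbolic} if $J$ is a hyperbolic set. When two maps $f_0$ and $f_1$ are involved, the objects attached to them carry the same index.

\subsection{Invariance under conjugacy}
Bedford and Dujardin \cite[Conj.~1.4]{bd} conjectured that if $f_0$ is hyperbolic, and a homeomorphism between neighborhoods of $\jstar_0$ and $\jstar_1$ in $\cd$ conjugates $f_0$ to $f_1$, then $f_1$ is hyperbolic. They proved this when $f_1$ is dissipative, and when $f_1$ is conservative and the conjugacy is Hölder \cite[Thms~3.6 and~3.8]{bd}. The conjugacy is central to their argument, since it matches the stable and unstable manifolds of the two maps.

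\subsection{Forgetting the dynamics}
In one variable the answer to Question~\ref{q:main} is negative: the Julia sets of $z^2$ and $z^2+\frac14$ are both Jordan curves. Part of this phenomenon survives in $\cd$. Radu and Tanase \cite[Thm~1.3]{rt} found dissipative semi-parabolic Hénon maps that are conjugate to hyperbolic ones on $J$ and on $J^+$. So neither of these two spaces determines hyperbolicity.

There are known criteria in terms of the \emph{complex geometry} of the Julia sets. Bedford and Smillie \cite[Thm~8.3]{bs8} deduce hyperbolicity from the existence of transverse Riemann surface laminations on $J^+$ and $J^-$. In \cite[\S2]{bd} transversality is weakened, and in the dissipative case it is shown that unstable manifolds of uniform size suffice if the global leaves are biholomorphic to $\cc$. These hypotheses are not visibly preserved by homeomorphisms.

\subsection{Results and outline}
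The answer to Question~\ref{q:main} is nevertheless positive.

\begin{mainthm}\label{thm:A}
Let $f_0$ and $f_1$ be complex Hénon maps, with $f_0$ hyperbolic. Assume that one of the following holds:
\begin{enumerate}[(a)]
\item there are open neighborhoods $N_i$ of $\jstar_i$ in $\cJ_i$ and a homeomorphism $\phi:N_0\to N_1$ such that $\phi(N_0\cap J_0^\pm)=N_1\cap J_1^\pm$;
\item the topological spaces $\cJ_0$ and $\cJ_1$ are homeomorphic.
\end{enumerate}
Then $f_1$ is hyperbolic.
\end{mainthm}

The homeomorphisms need not commute with the dynamics or extend to an open subset of $\cd$, and the degrees and Jacobians are arbitrary. Behind Theorem~\ref{thm:A} lies a criterion that involves a single map and a single Julia set.

\begin{defi}
A \emph{product chart} of a closed set $Y\subset\cd$ is a homeomorphism $h$ from $\dd\times T$ onto an open subset of $Y$, where $\dd$ is the unit disk and $T$ is any topological space. Its \emph{plaques} are the sets $L_t=h(\dd\times\set{t})$. We say that $Y$ is \emph{locally a product} at $x$ if $x$ lies in the image of a product chart.
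\end{defi}

No compatibility between different charts is required.

\begin{mainthm}\label{thm:B}
\
\begin{enumerate}[(1)]
\item A dissipative complex Hénon map is hyperbolic if and only if $J^-$ is locally a product at every point of $\jstar$.
\item A conservative complex Hénon map is hyperbolic if and only if $J$ is disconnected and $J^-$ is locally a product at every point of $J$.
\end{enumerate}
\end{mainthm}

By the examples of \cite{rt}, one cannot replace $J^-$ by $J^+$ in (1).

A conjugacy as in \cite{bd} does satisfy (a) on smaller neighborhoods, but this is only clear once $f_1$ is known to be hyperbolic (compare \cite[Rmk~2.6]{bd}). We therefore record separately that one of our lemmas also gives the conjecture in full.

\begin{mainthm}\label{thm:C}
Let $f_0$ and $f_1$ be complex Hénon maps, with $f_0$ hyperbolic. If a homeomorphism between neighborhoods of $\jstar_0$ and $\jstar_1$ in $\cd$ conjugates $f_0$ to $f_1$, then $f_1$ is hyperbolic.
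\end{mainthm}

In \S\ref{sec:charts} we show that the plaques of any product chart of $J^-$ are holomorphic when $f$ is stably disconnected (Theorem~\ref{thm:straight}). In \S\ref{sec:criterion} we deduce expansion along these plaques and prove Theorem~\ref{thm:B}. Theorems~\ref{thm:A} and~\ref{thm:C} are proved in \S\ref{sec:invariance}.

\section{Product charts are holomorphic}\label{sec:charts}

\subsection{Preliminaries}
We use the following known facts, and their counterparts for $f^{-1}$.

\begin{enumerate}[(P1)]
\item \cite{bs1} The Green functions $G^\pm$ are continuous, non-negative and plurisubharmonic. They are pluriharmonic off $J^\pm$, vanish exactly on $K^\pm$, and satisfy $G^\pm\circ f^{\pm1}=dG^\pm$. Moreover $\max(G^+,G^-)=\log^+\norm{\cdot}+O(1)$.

\item \cite{fm} If $\abs{\jac f}\leq1$ then $\Int K^-\subset\Int K^+$. Hence $K^-\cap J^+=J$, $K^-\cap\cJ=J^-$ and $K^-\cap U^+\subset J^-$.

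\item \cite{bs2}, \cite[\S9]{bls}, \cite[\S5]{dl} Let $p$ be a saddle of period $m$. Then $W^u(p)$ is dense in $J^-$. It is the image of an injective holomorphic immersion $\psi:\cc\to\cd$ with $f^m(\psi(\zeta))=\psi(\lambda\zeta)$, where $\abs\lambda>1$. By (P1), $\psi$ has finite order, that is, $\log^+\norm{\psi(\zeta)}=O(1+\abs\zeta^\rho)$ for some $\rho$. The transverse homoclinic points of $p$ are dense in $\jstar$, which is a perfect set. Every disk in $W^s(p)$ that meets both $K^-$ and $U^-$ contains such a homoclinic point.

\item \cite[Thms~0.1, 5.1, Cor.~7.4]{bs6} The map $f$ is \emph{stably disconnected} if for some (equivalently, every) saddle $p$, the set $W^s(p)\cap K^-$ has a compact component in the intrinsic topology of $W^s(p)$. Otherwise it is \emph{stably connected}. The unstable notions are obtained from $f^{-1}$. The set $J$ is connected if and only if $f$ is stably or unstably connected. A dissipative map is stably disconnected. For a conservative map, stable and unstable connectedness are equivalent.

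\item \cite[Thm~2.1, Prop.~2.7]{bs6} If $f$ is unstably connected, the Böttcher function extends to a locally trivial fibration $\varphi^+:J^-\cap U^+\to\cc\setminus\cdd$, with $\log\abs{\varphi^+}=G^+$ and $\varphi^+\circ f=(\varphi^+)^d$. The set $J^-\cap U^+$ is laminated by dense leaves, on each of which $\varphi^+$ is a universal covering.

\item \cite{bs1} Let $f$ be hyperbolic with $\abs{\jac f}\leq 1$, and let $S$ be the finite set of its attracting periodic points. Then $J=\jstar$, and the stable and unstable manifolds of points of $J$ are entire curves which laminate $J^+$ and $J^-\setminus S$ respectively. In addition $f$ is stably disconnected (by (P4) and \cite[Cor.~A.3]{bs7}).

\item \cite{bs7} If $f$ is hyperbolic and unstably connected, then $J^-\cap U^+$ is locally homeomorphic to the product of a disk and a Cantor set.

\item \cite{saddle} If $\jstar$ is a hyperbolic set, then $f$ is hyperbolic.
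\end{enumerate}

We also need the following observation.

\begin{enumerate}[(P9)]
\item A holomorphic disk that meets transversally the stable manifold of a saddle, or of a point of a hyperbolic set, is not contained in $K^+$.
\end{enumerate}
Indeed, on a disk in $K^+$ the forward iterates are locally bounded by (P1), hence so are their derivatives. But vectors transverse to the stable manifold grow exponentially.

\subsection{Limits of holomorphic cells}
A \emph{cell} is a continuous injective map $\gamma:\cdd\to\cd$. It is \emph{holomorphic} if there is a homeomorphism $k$ of $\cdd$ such that $\gamma\circ k$ is a holomorphic immersion on $\dd$. We then call $\gamma\circ k$ a \emph{conformal parameterization} of $\gamma$. By Carathéodory's theorem, a cell whose image is a closed Jordan domain in an unstable manifold is holomorphic.

The next lemma requires no bound on areas. Its proof uses the three-point normalization familiar from the Plateau problem. The smoothness of a limit of embedded disks, which is its last step, also plays a role in \cite{lp}.

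\begin{lem}\label{lem:cells}
Let $(\gamma_n)$ be a sequence of holomorphic cells converging uniformly to a cell $\gamma$. Then $\gamma$ is holomorphic. Along a subsequence, suitable conformal parameterizations of the $\gamma_n$ converge uniformly on $\cdd$ to a conformal parameterization of $\gamma$.
\end{lem}

\begin{proof}
Let $\theta_n=\gamma_n\circ k_n$ be conformal parameterizations. After extracting, and composing all the cells with a reflection if needed, we may assume that $k_n$ preserves orientation. Precomposing with an automorphism of $\dd$, we arrange that $k_n$ fixes the cube roots of unity. Write $k_n(e^{is})=e^{i\kappa_n(s)}$, where $\kappa_n$ is increasing and fixes $\frac{2\pi}3\mathbb Z$ pointwise. By Helly's theorem we may assume that $\kappa_n$ converges pointwise to a non-decreasing function $\kappa$. The jumps of $\kappa$ are at most $4\pi/3$.

The boundary values of $\theta_n$ converge pointwise and boundedly to $\beta(s)=\gamma(e^{i\kappa(s)})$. So $\theta_n$ converges on $\dd$ to the Poisson integral $\theta$ of $\beta$, which is bounded and holomorphic. Along the segments in $\dd$ ending at $e^{is}$, the limits of $\theta$ are the various strict convex combinations of $\beta(s-)$ and $\beta(s+)$. By Lindelöf's theorem all these limits agree, so $\beta(s-)=\beta(s+)$. Since $\gamma$ is injective and the jumps of $\kappa$ are less than $2\pi$, it follows that $\kappa$ is continuous. By monotonicity $\kappa_n\to\kappa$ uniformly, and by the maximum principle $\theta_n\to\theta$ uniformly on $\cdd$.

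Consequently $\gamma\circ k_n\to\theta$, and $k_n$ converges uniformly to $k=\gamma^{-1}\circ\theta$. The map $k$ is onto, so $\theta$ is not constant. The fibers of $k$ are connected. Indeed, if $k(a)=k(b)=c$, then for large $n$ the set $\set{\abs{k_n-c}\leq\varepsilon}$ is a continuum that contains $a$ and $b$ and on which $\abs{k-c}\leq2\varepsilon$. A Hausdorff limit of these continua as $\varepsilon\to0$ lies in $k^{-1}(c)$. On the other hand, a fiber of $\theta$ is discrete in $\dd$ and contains no arc of $\partial\dd$. So the fibers of $k$ are points, and $k$ is a homeomorphism.

Finally, consider the holomorphic map
$$\Theta:\dd^2\to\cd,\qquad \Theta(a,b)=\frac{\theta(a)-\theta(b)}{a-b}.$$
As $\theta$ is injective, the zeros of $\Theta$ are the points $(a,a)$ with $\theta'(a)=0$, so they are isolated. Isolated zeros of a holomorphic map $\dd^2\to\cd$ persist under perturbation, whereas the analogous maps $\Theta_n$ have no zeros. Hence $\theta$ is an immersion.
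\end{proof}

\subsection{An isolated unstable manifold}
The presence of many point components in the slices of a disconnected Julia set is known from \cite{bs6, connex}. We need a version of this at a periodic point.

\begin{lem}\label{lem:isolated}
If $f$ is stably disconnected, there is a saddle $q$ such that:
\begin{enumerate}[(i)]
\item $q$ is surrounded in $W^s(q)$ by a smooth Jordan curve $\Gamma\subset U^-$;
\item every $y\in W^u(q)$ has an open neighborhood $P_y$ in $\cd$ such that the component $\Delta_y$ of $y$ in $K^-\cap P_y$ is an embedded holomorphic disk, which is a neighborhood of $y$ in $W^u(q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p$ be any saddle. A compact component of $W^s(p)\cap K^-$ lies in a smooth Jordan domain $D\subset W^s(p)$ with $\partial D\subset U^-$. By (P3), $D$ contains a transverse homoclinic point $z$. By the Birkhoff--Smale theorem, $z$ belongs to a compact hyperbolic set in which periodic points are dense. For large $n$ we have $f^n(\overline D)\subset W^s_\loc(f^n(z))$. If $q$ is a periodic point of this hyperbolic set close to $f^n(z)$, then $W^s_\loc(q)$ is $C^1$ close to $W^s_\loc(f^n(z))$. So it contains a Jordan curve $\Gamma$ close to $f^n(\partial D)$ that surrounds $q$. Since $U^-$ is open, (i) follows.

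Let $m$ be the period of $q$ and $g=f^m$. Choose coordinates $(u,v)$ on a bidisk $Q'$ centered at $q$, in which $W^u_\loc(q)=\set{v=0}$ and $W^s_\loc(q)=\set{u=0}$. In a smaller bidisk $Q$ we have $g^{-1}(Q)\subset Q'$ and $\abs{u\circ g^{-1}}\leq\abs u$, and every point whose backward $g$-orbit stays in $Q$ lies in $\set{v=0}$. Replacing $\Gamma$ by a forward iterate, we may assume that it bounds a domain $D_\Gamma\Subset Q\cap\set{u=0}$. For small $\delta$, the wall $\set{\abs u<\delta}\times\Gamma$ lies in $U^-$.

Put $P=\set{\abs u<\delta}\times D_\Gamma$, and let $\Delta$ be the component of $q$ in $K^-\cap P$. The set $g^{-1}(\Delta)$ is connected, contains $q$, lies in $Q'\cap\set{\abs u<\delta}$ and avoids the wall. Hence $g^{-1}(\Delta)\subset\Delta$, and therefore $\Delta=P\cap\set{v=0}$. For $y\in W^u(q)$, take $P_y=g^n(P)$ with $n$ so large that $y\in g^n(\Delta)$.
\end{proof}

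Isolation at a single point propagates along a whole plaque.

\begin{lem}\label{lem:component}
Let $h:\dd\times T\to Y$ be a product chart and $y=h(z,t)$. Suppose that the component of $y$ in some neighborhood of $y$ in $Y$ is contained in a topological surface. Then $L_t$ is a connected component of $h(\dd\times T)$.
\end{lem}

\begin{proof}
The space $T$ is homeomorphic to a locally closed subset of $\cd$, so it is locally compact and metrizable. Choose a disk $D\ni z$ and a compact neighborhood $T'$ of $t$ such that $h(D\times T')$ lies in the given neighborhood. Let $C$ be the component of $t$ in $T'$. Then $h(D\times C)$ lies in a surface, in which $h(D\times\set t)$ is open by invariance of domain. So $t$ is isolated in $C$, and $C=\set t$. As $T'$ is compact, $t$ has arbitrarily small clopen neighborhoods in $T'$, and the small ones are clopen in $T$. Thus $\set t$ is a component of $T$.
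\end{proof}

\subsection{Straightening the charts}
A piece of $W^u(q)$ lying in a plaque could a priori go to infinity in $W^u(q)$ before filling that plaque. We control this with the Denjoy--Carleman--Ahlfors theorem, which was applied to invariant manifolds of Hénon maps in \cite{dl}. We use it in the following form \cite[Ch.~8]{hayman}. \emph{If $k\geq2$ non-negative, non-constant subharmonic functions on $\cc$ have pairwise disjoint positivity sets and are $O(1+\abs\zeta^\rho)$, then $k\leq2\rho$.}

\begin{lem}\label{lem:dca}
Let $\psi:\cc\to\cd$ be an entire map of finite order, and let $B'\Subset B$ be concentric balls. Only finitely many components of $\psi^{-1}(B)$ contain an unbounded component of $\psi^{-1}(B')$.
\end{lem}

\begin{proof}
We may assume that the balls are centered at $0$. Let $r'<r$ be their radii, and fix $s\in(r',r)$. Suppose that $\Omega_1,\dots,\Omega_k$ are distinct components as in the statement, with $k\geq2$. Each $\Omega_j$ contains a closed, connected, unbounded set on which $\norm\psi\leq r'$. Cover this set by a locally finite family of small disks on which $\norm\psi<s$. König's lemma then gives a simple polygonal path $\sigma_j\subset\Omega_j$ tending to infinity, along which $\norm\psi<s$. Truncate these paths so that they start on a common circle $\set{\abs\zeta=R}$ and otherwise stay outside it. They cut $\set{\abs\zeta>R}$ into $k$ sectors $S_1,\dots,S_k$, each of which is a Jordan domain in the Riemann sphere.

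The map $\psi$ is unbounded on every $S_j$. Otherwise the Phragmén--Lindelöf principle, applied to the subharmonic function $\norm\psi$, would give $\limsup\norm{\psi(\zeta)}\leq s$ as $\zeta\to\infty$ in $S_j$. The two paths bounding $S_j$ would then be joined within $\psi^{-1}(B)$, which they are not.

Fix $M$ larger than $s$ and than $\max_{\abs\zeta\leq R}\norm{\psi(\zeta)}$. Let $v_j$ be equal to $\log^+(\norm\psi/M)$ on $S_j$ and to $0$ elsewhere. These functions are subharmonic and non-constant, with disjoint positivity sets. Hence $k\leq2\rho$, where $\rho$ is as in (P3).
\end{proof}

Let $\cR$ be the set of points at which $J^-$ is locally a product. It is invariant, and open in $J^-$.

\begin{thm}\label{thm:straight}
Let $f$ be a stably disconnected complex Hénon map. Then $\cR$ carries an $f$-invariant lamination by Riemann surfaces, such that the plaques of every product chart of $J^-$ are open subsets of leaves.
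\end{thm}

\begin{proof}
Let $q$ be given by Lemma~\ref{lem:isolated}, let $\psi$ parameterize $W^u(q)$, and let $h:\dd\times T\to J^-$ be a product chart. By Lemmas~\ref{lem:isolated} and~\ref{lem:component},
\begin{equation}\label{eq:component}
\text{every plaque that meets $W^u(q)$ is a component of $h(\dd\times T)$.}
\end{equation}
Since $W^u(q)$ is dense in $J^-$, this concerns a dense set of parameters $t$.

The space $T$ has no isolated point. Otherwise $J^-$ would coincide with the curve $\Delta_y$ near some $y\in W^u(q)$. The continuous function $G^-$ would be pluriharmonic off this curve, hence pluriharmonic near $y$. Having a minimum at $y$, it would vanish near $y$, contrary to $y\in\partial K^-$.

\smallskip
\emph{Step 1: a dense set of holomorphic cells.} Fix $x=h(z_0,t_0)$ and balls $B'\Subset B$ centered at $x$, with $B\cap J^-\subset h(\dd\times T)$. Choose a round disk $D\Subset\dd$ centered at $z_0$ and an open neighborhood $T'$ of $t_0$ such that $h(\overline D\times T')\subset B'$. For $t\in T'$, view $\gamma_t=h(\cdot,t)\vert_{\overline D}$ as a cell.

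By \eqref{eq:component}, $\psi$ maps each component of $\psi^{-1}(B)$ into a single plaque. Call $t$ \emph{exceptional} if $L_t$ contains the image of an unbounded component of $\psi^{-1}(B')$. By Lemma~\ref{lem:dca}, only finitely many $t$ are exceptional. So the non-exceptional $t$ for which $\gamma_t(D)$ meets $W^u(q)$ are dense in $T'$.

Take such a $t$, and a component $\Omega$ of $\psi^{-1}(B')$ whose image meets $\gamma_t(D)$. Then $\psi(\Omega)\subset L_t$, and $\Omega$ is bounded. The set $\psi(\Omega)$ is open in $L_t$ by invariance of domain. It is closed in $B'$, because $\overline\Omega$ is compact and $\psi(\partial\Omega)\subset\partial B'$. Hence it contains the connected set $\gamma_t(\overline D)$. As $\psi$ is a homeomorphism from $\overline\Omega$ onto its image, $\gamma_t(\overline D)$ is a closed Jordan domain in $W^u(q)$. Thus $\gamma_t$ is holomorphic.

\smallskip
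\emph{Step 2: all plaques are holomorphic.} The cell $\gamma_t$ depends continuously on $t$. By Lemma~\ref{lem:cells}, it is holomorphic for every $t\in T'$. By the same lemma, whenever $t_n\to t$, conformal parameterizations of $\gamma_{t_n}$ converge along a subsequence to one of $\gamma_t$. Since $x$ was arbitrary, all plaques are complex submanifolds. Moreover, in suitable affine coordinates near $x$, the plaques are disjoint holomorphic graphs over a fixed disk, depending continuously on $t$.

\smallskip
\emph{Step 3: the charts are compatible.} Let $V\subset h(\dd\times T)$ be a holomorphic disk meeting a plaque $L_t$. If the intersection had an isolated point, then by Step~2 and the persistence of proper intersections, $V$ would meet all nearby plaques. Some of these are different from $L_t$ and are components of $h(\dd\times T)$, which is absurd because $V$ is connected. So $V\subset L_t$ by analytic continuation. It follows that the plaques of any two charts through a given point agree near that point, and the charts define a lamination. It is invariant because $f\circ h$ is again a product chart.
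\end{proof}

\section{A topological criterion for hyperbolicity}\label{sec:criterion}

In this section $f$ is stably disconnected, $\abs{\jac f}\leq1$, and $\jstar\subset\cR$. The word \emph{leaf} refers to the lamination of Theorem~\ref{thm:straight}, and $E^u$ denotes its tangent line field, which is continuous and invariant.

\subsection{Expansion along the leaves}
We start with a standard remark.

\begin{lem}\label{lem:complement}
Assume that $\norm{Df^n\vert_{E^u}}\geq c\mu^n$ on $\jstar$ for all $n\geq0$, with $c>0$ and $\mu^2>\abs{\jac f}$. Then $E^u$ has a continuous invariant complement $E^s$ on $\jstar$, and $\norm{Df^n\vert_{E^s}}\leq C(\abs{\jac f}/\mu)^n$.
\end{lem}

\begin{proof}
Continuous complements of $E^u$ are the graphs of continuous bundle maps $(E^u)^\perp\to E^u$. Pulling back by $Df^n$ acts affinely on the Banach space of these maps. Its linear part has norm at most $\sup\abs{\jac f}^n\norm{Df^n\vert_{E^u}}^{-2}$, which tends to $0$. So there is a unique invariant complement. Its angle with $E^u$ is bounded from below, and the estimate follows by computing the Jacobian.
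\end{proof}

Measuring expansion with sublevel sets of $G^+$ goes back to \cite{bs8}; see also \cite[Prop.~2.10]{bd}. In the version below, the escaping points may lie anywhere in the leaf.

\begin{prop}\label{prop:expansion}
If no leaf through a point of $\jstar$ is contained in $K^+$, then $f$ is hyperbolic.
\end{prop}

\begin{proof}
For $\eta>0$ put $\cR_\eta=\cR\cap\set{G^+<\eta}$. This is a bounded subset of $\cd$, so the leaves of the lamination induced on it are hyperbolic Riemann surfaces. Let $\abs\cdot_\eta$ be their Poincaré metric. The Cauchy estimates bound $\abs\cdot_\eta$ from below by a multiple of the Euclidean norm. On a compact subset of $\cR_\eta$ the leaves contain disks of uniform size, which gives a similar bound from above. Since $f(\cR_\eta)=\cR_{d\eta}$, we have
\begin{equation}\label{eq:isometry}
\abs{Df(v)}_{d\eta}=\abs v_\eta\quad\text{for every leafwise tangent vector $v$ of $\cR_\eta$.}
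\end{equation}

Every $x\in\jstar$ is joined in its leaf to a point where $G^+>0$, and such a path can be followed in nearby leaves. By compactness there are $\eta>0$ and a compact set $Q\subset\cR$ such that every $x\in\jstar$ is joined to $\set{G^+\geq\eta}$ by a leafwise path in $Q$ of uniformly bounded Euclidean length. Stop this path when it first reaches $\set{G^+=\eta}$. It then lies in $Q\cap\set{G^+\leq\eta}$, which is a compact subset of $\cR_{d\eta}$. So its length for $\abs\cdot_{d\eta}$ is at most some $\ell$ independent of $x$.

Let $\pi$ be a universal covering by $\dd$ of the leaf of $\cR_{d\eta}$ through $x$, with $\pi(0)=x$. Every holomorphic disk centered at $x$ in the leaf of $\cR_\eta$ lifts under $\pi$ to a disk centered at $0$ that omits a point $a$ at hyperbolic distance at most $\ell$ from $0$. Comparing the Poincaré metrics of $\dd\setminus\set a$ and $\dd$ at $0$, we obtain $\lambda=\lambda(\ell)>1$ such that $\abs\cdot_\eta\geq\lambda\abs\cdot_{d\eta}$ along $\jstar$. With \eqref{eq:isometry} this gives
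$$\abs{Df(v)}_\eta\geq\lambda\abs v_\eta\quad\text{for } v\in E^u\vert_{\jstar}.$$
So $E^u$ is uniformly expanded along $\jstar$. By Lemma~\ref{lem:complement}, $\jstar$ is a hyperbolic set, and we conclude by (P8).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
The conditions are necessary by (P4) and (P6). Conversely, in both cases $f$ is stably disconnected by (P4), and $\jstar\subset\cR$. It remains to check the hypothesis of Proposition~\ref{prop:expansion}.

\smallskip
\emph{The dissipative case.} As in \cite[\S2.3]{bd}, we go through a dominated splitting. Through each point of $\jstar$ the leaf contains a disk of uniform size. These disks lie in $K^-$, so by (P1) their backward iterates are uniformly bounded. The Cauchy estimates give $\norm{Df^{-n}\vert_{E^u}}\leq C$ on $\jstar$ for $n\geq0$. Thus Lemma~\ref{lem:complement} applies with $\mu=1$, and yields a dominated splitting $E^s\oplus E^u$ in which $E^s$ is uniformly contracted.

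By the strong stable manifold theorem \cite[\S5]{hps}, there is a continuous family of $C^1$ disks $W^{ss}_\loc(x)$, $x\in\jstar$, tangent to $E^s$ at $x$ and contained in the stable set of $x$. If $p$ is a saddle close to $x\in\jstar$, then $W^{ss}_\loc(p)\subset W^s(p)$ meets the plaque through $x$ transversally. By (P9), this plaque is not contained in $K^+$.

\smallskip
\emph{The conservative case.} Here $J\subset\cR$. The backward orbit of any point of $J^-$ accumulates on $J^-\cap K^+$, which equals $J$ by (P2) applied to $f^{-1}$. Since $\cR$ is open and invariant, $\cR=J^-$. If a leaf were contained in $K^+$, its closure would be a compact union of leaves. At a point of this closure where $\norm\cdot^2$ is maximal, the maximum principle would fail along the plaque. \qed

\section{Topological invariance of hyperbolicity}\label{sec:invariance}

\subsection{Proof of Theorem~\ref{thm:A} under assumption (a)}
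We have $\phi(J_0)=J_1\cap N_1\supset\jstar_1$. By (P6), applied to $f_0$ or $f_0^{-1}$, both $J_1^+$ and $J_1^-$ are locally products at every point of $\jstar_1$. If $\abs{\jac f_1}\neq1$, Theorem~\ref{thm:B}(1) applies to $f_1$ or $f_1^{-1}$. So assume that $f_1$ is conservative.

We claim that $f_1$ is stably disconnected. If not, $J_1$ is connected. The set $\phi(J_0)$ is compact and open in $J_1$, so it equals $J_1$, and $J_0$ is connected too. By (P4), after replacing both maps by their inverses if needed, we may assume that $f_0$ is unstably connected; $f_1$ remains stably connected.

Let $p$ be a saddle of $f_1$ and $x=\phi^{-1}(p)$. Take a product chart of $J_0^-$ at $x$, inside $N_0$, whose plaques are pieces of unstable manifolds. The plaque through $x$ meets $U_0^+$ by (P9). By (P7) and Lemma~\ref{lem:component}, it is a component of the image of the chart. Hence the component of $p$ in some neighborhood of $p$ in $J_1^-$ is a topological disk. By invariance of domain, this disk coincides with $W^u_\loc(p)$ near $p$. Now $W^s(p)\cap K_1^-\subset J_1^-$ by (P2), and $W^s_\loc(p)\cap W^u_\loc(p)=\set p$. So $W^s(p)\cap K_1^-$ contains no small non-trivial continuum through $p$, and $\set p$ is a component of this set. This contradicts stable connectedness and proves the claim.

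Theorem~\ref{thm:straight} therefore applies to $f_1$. For $x\in J_0$, the leaf through $\phi(x)$ contains the image under $\phi$ of a small disk of $W^u(x)$ about $x$. This disk is not contained in $J_0^+$, by (P9), so the leaf is not contained in $J_1^+$. Since $J_1^-\cap K_1^+\subset J_1^+$, it is not contained in $K_1^+$ either. Proposition~\ref{prop:expansion} shows that $f_1$ is hyperbolic. \qed

\subsection{Ends and singular points of $\cJ$}
Under assumption (b), we must first recover $J^-$ from the abstract space $\cJ$. For $R\geq0$ put
$$\cE^+(R)=J^+\cap\set{G^->R},\qquad\cE^-(R)=J^-\cap\set{G^+>R}.$$
These sets are disjoint, unbounded and open in $\cJ$. The complements of $\cE^+(R)\cup\cE^-(R)$ in $\cJ$ are compact and exhaust $\cJ$.

\begin{lem}\label{lem:ends}
For every complex Hénon map, the sets $\cE^\pm(R)$ are connected. Thus $\cJ$ has exactly two ends.
\end{lem}

\begin{proof}
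By symmetry it is enough to treat $\cE^-(R)$. If $f$ is unstably connected, then by (P5) the part of a leaf where $G^+>R$ is a half-plane, and it is dense in $\cE^-(R)$.

Otherwise, Lemma~\ref{lem:isolated}(i) for $f^{-1}$ gives a saddle $q$ surrounded in $W^u(q)\simeq\cc$ by a Jordan curve $\Gamma\subset U^+$. Let $m$ be the period of $q$. The curves $f^{mn}(\Gamma)$ surround $q$ and go to infinity in $W^u(q)$, and they lie in $\set{G^+>R}$ for large $n$. By the maximum principle, each component of $W^u(q)\cap\set{G^+>R}$ is unbounded in $W^u(q)$, so it meets all but finitely many of these curves. Hence there is only one component, and it is dense in $\cE^-(R)$ by (P3).
\end{proof}

\begin{lem}\label{lem:loops}
Let $R\geq 0$.
\begin{enumerate}[(i)]
\item If $f$ is stably disconnected, $\cE^+(R)$ contains a loop that is not null-homotopic in $\cE^+(0)$.
\item If $f$ is conservative and $J$ is connected, every loop in $\cE^\pm(R)$ is null-homotopic in $\cE^\pm(R)$.
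\end{enumerate}
\end{lem}

\begin{proof}
(i) A high backward iterate $\Gamma'$ of the curve $\Gamma$ of Lemma~\ref{lem:isolated} lies in $\cE^+(R)$. On the disk it bounds in a stable manifold, $G^-$ is subharmonic, vanishes at an interior point and is positive on the boundary. So it is not harmonic there, and $\int_{\Gamma'}d^cG^-\neq0$. But $d^cG^-$ is closed in $U^-\supset\cE^+(0)$.

(ii) By (P4), $f$ is both stably and unstably connected, so it is enough to treat a loop $\sigma$ in $\cE^-(R)$. We use (P5). The winding number of $\varphi^+\circ\sigma$ is $d^n$ times that of $\varphi^+\circ f^{-n}\circ\sigma$ for every $n$, so it is zero. By the homotopy lifting property, $\sigma$ is freely homotopic in $\cE^-(R)$ to a loop in a fiber $\tau=(\varphi^+)^{-1}(u)$, with $\abs u$ as large as we wish.

For large $\abs u$, the fiber $\tau$ is a compact subset of a holomorphic disk $V\subset U^+$, which is a level curve of the Böttcher function near infinity \cite[\S1]{bs6}. By (P2), $\tau=K^-\cap V$. Fill in the components of the complement of the new loop that are relatively compact in $V$. The resulting set lies in $\tau$, by the maximum principle for $G^-$. It is a locally connected continuum that does not separate the plane, so it is contractible by Borsuk's theorem.
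\end{proof}

Let $\Sing(\cJ)$ be the closed set of points at which $\cJ$ is not locally a product.

\begin{lem}\label{lem:sing}
If $f$ is stably disconnected, then $\jstar\subset\Sing(\cJ)$.
\end{lem}

\begin{proof}
Let $q$ be as in Lemma~\ref{lem:isolated}. If the image of a product chart of $\cJ$ meets $\jstar$, it contains a transverse homoclinic point $y$ of $q$. It then contains small disks $D^u\subset W^u(q)$ and $D^s\subset W^s(q)$ with $D^u\cap D^s=\set y$. By (P9), $D^u$ contains a point $y'\in U^+$, and near $y'$ we have $\cJ=J^-$. By Lemmas~\ref{lem:isolated} and~\ref{lem:component}, the plaque through $y'$ is a component of the image of the chart, so it contains $D^u\cup D^s$. By invariance of domain both disks are open in this plaque. Hence so is $\set y$, which is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A} under assumption (b)}
Let $\phi:\cJ_0\to\cJ_1$ be a homeomorphism. Passing to the inverse changes neither $\cJ$ nor hyperbolicity, so we may assume that $\abs{\jac f_i}\leq1$ for $i=0,1$. By (P6), $f_0$ is stably disconnected.

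\smallskip
\emph{Step 1: $f_1$ is stably disconnected.} Otherwise $f_1$ is conservative and $J_1$ is connected. Since $\phi$ and $\phi^{-1}$ are proper, we can choose $R$, and then $R'$, such that
$$\phi^{-1}\big(\cE_1^+(R)\cup\cE_1^-(R)\big)\subset\cE_0^+(0)\cup\cE_0^-(0),\qquad\phi\big(\cE_0^+(R')\big)\subset\cE_1^+(R)\cup\cE_1^-(R).$$
By Lemma~\ref{lem:loops}(ii), every loop in $\cE_0^+(R')$ is then null-homotopic in $\cE_0^+(0)\cup\cE_0^-(0)$, hence in $\cE_0^+(0)$. This contradicts Lemma~\ref{lem:loops}(i).

\smallskip
\emph{Step 2: the sets $\phi(J_0^\pm)$ are $f_1$-invariant.} By Lemma~\ref{lem:sing} and (P6),
$$J_0\subset\Sing(\cJ_0)\subset J_0\cup S_0.$$
So $J_0$ is the set of non-isolated points of $\Sing(\cJ_0)$. As $\jstar_1$ is a perfect subset of $\Sing(\cJ_1)$, we get $\jstar_1\subset\phi(J_0)$.

The space $\cJ_0\setminus J_0$ is the disjoint union of the open sets $J_0^+\setminus J_0$ and $J_0^-\setminus J_0$. By (P2) the first one is $\cE_0^+(0)$, so by Lemma~\ref{lem:ends} it is a component of $\cJ_0\setminus J_0$. Therefore a homeomorphism of $\cJ_0$ that fixes both ends preserves $J_0$ and $\cE_0^+(0)$. It then preserves $J_0^+=J_0\cup\cE_0^+(0)$ and $J_0^-=\cJ_0\setminus\cE_0^+(0)$. This applies to $\phi^{-1}\circ f_1\circ\phi$.

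\smallskip
\emph{Step 3: one of these sets is $J_1^-$.} By Lemma~\ref{lem:ends}, there is a sign $\epsilon$ such that $\phi(\cE_0^\epsilon(R))\subset\cE_1^-(0)$ for large $R$. Put $Z=\phi(J_0^\epsilon)$. This closed invariant set lies in $J_1^-$ outside a compact set. So $G_1^-$ is bounded on $Z$, and by invariance it vanishes there. Thus $Z\subset K_1^-\cap\cJ_1=J_1^-$.

Let $q$ be the saddle of $f_1$ given by Lemma~\ref{lem:isolated}. Since $q\in\phi(J_0)$, the set $Z$ contains a topological disk about $q$, which we may take inside $P_q$. This disk lies in $\Delta_q$, so by invariance of domain it is a neighborhood of $q$ in $W^u(q)$. As $Z$ is closed and invariant, it contains $\overline{W^u(q)}=J_1^-$. Hence $Z=J_1^-$.

\smallskip
\emph{Step 4: conclusion.} The homeomorphism $\phi:J_0^\epsilon\to J_1^-$ carries product charts to product charts, so $\jstar_1\subset\phi(J_0)\subset\cR_1$. For $x\in J_0$, Theorem~\ref{thm:straight} shows that the leaf through $\phi(x)$ contains the image of the whole stable or unstable manifold of $x$, according to the sign $\epsilon$. That manifold is an entire curve and $\phi$ is proper, so the leaf is unbounded. Since $K_1^+\cap K_1^-$ is compact, the leaf is not contained in $K_1^+$. By Proposition~\ref{prop:expansion}, $f_1$ is hyperbolic. \qed

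\subsection{Proof of Theorem~\ref{thm:C}}
Let $\phi$ be the conjugacy. By the first assertion of \cite[Prop.~3.1]{bd}, which holds for any Jacobian, $\phi(J_0)=\jstar_1$. For $x\in J_0$, parameterize a closed local unstable manifold of small fixed size by $\cdd$, sending $0$ to $x$, and let $\gamma_x$ be the composition with $\phi$. Locally these cells can be chosen to depend continuously on $x$. By the uniform continuity of $\phi$ near $J_0$,
\begin{equation}\label{eq:shrink}
\sup_{x\in J_0}\operatorname{diam}f_1^{-n}\big(\gamma_x(\cdd)\big)\longrightarrow0\quad\text{as }n\to+\infty.
\end{equation}

If $\phi(x)$ is a saddle, \eqref{eq:shrink} shows that a backward iterate of $\gamma_x(\cdd)$ lies in $W^u_\loc(\phi(x))$, so $\gamma_x$ is holomorphic. Saddles are dense in $\jstar_1$, so by Lemma~\ref{lem:cells} every $\gamma_x$ is holomorphic. Let $\theta_x$ be a conformal parameterization with $\theta_x(0)=\phi(x)$. By the same lemma and compactness, $\norm{\theta_x'(0)}$ is bounded from below, and the lines $\cc\,\theta'_x(0)$ form a continuous field $E^u$ on $\jstar_1$. This field is invariant because $\phi$ is a conjugacy.

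By \eqref{eq:shrink} and the Cauchy estimates, $\norm{Df_1^{-n}\vert_{E^u}}\to0$ uniformly on $\jstar_1$. So $E^u$ is uniformly expanded. Stable manifolds give in the same way a uniformly contracted invariant line field $E^s$, which is necessarily transverse to $E^u$. Thus $\jstar_1$ is a hyperbolic set, and (P8) concludes the proof. \qed

\subsection{Concluding remarks}

\subsubsection{}
Theorem~\ref{thm:B} also gives statements about $J^-$ alone. For instance, a dissipative map whose set $J^-$ is homeomorphic to that of a hyperbolic map without attracting cycles, such as a horseshoe, is hyperbolic.

\subsubsection{}
We have not proved that the criterion of Theorem~\ref{thm:B}(1) holds verbatim for conservative maps. The disconnectedness of $J$ is needed to apply Lemma~\ref{lem:isolated}; no conservative map with connected Julia set is known (see \cite[\S3]{equilibrium}). The product structure along all of $J$ is needed to exclude bounded leaves. Neither restriction affects Theorems~\ref{thm:A} and~\ref{thm:C}.

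\end{document}
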